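\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{property}{Property}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\sys}{\operatorname{sys}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}

\numberwithin{equation}{section}

\begin{document}

\title{Asymptotic monotonicity of maximal systoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is not known whether the maximal systole $s_g$ of a closed hyperbolic surface of genus $g$, or the optimal systolic area $\sigma_g$ of a Riemannian one, increases with $g$. We prove asymptotic forms of both statements. For $g$ in a set of logarithmic density one, $\max_{h\le g}s_h$ is asymptotic to $\inf_{h\ge g}s_h$, and $\sigma_h>\sigma_g$ for all $h\ge(1+o(1))g$. For every $g$ we show that $s_{g+1}\ge s_g-2\log s_g$. We also show that exact monotonicity cannot be obtained from length non-increasing maps of degree one.
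\end{abstract}

\maketitle

\section{Introduction}

The systole of a closed surface is the length of its shortest non-contractible curve. Among hyperbolic surfaces of genus $g$ it has a maximum, denoted $s_g$. If all Riemannian metrics are allowed, the corresponding invariant is the systolic area $\sigma_g$, the infimum of the areas of surfaces of genus $g$ and systole $1$.

The rough growth of both sequences is known. An area argument gives $s_g\le 2\log g+O(1)$, and Buser and Sarnak \cite{BS} found arithmetic surfaces with systole at least $\frac43\log g-O(1)$. Together with a theorem of Gromov \cite{Gr}, their work shows that $\sigma_g$ has order $g/(\log g)^2$. It is much less clear how the values in different genera are related. Balacheff and Parlier \cite{BP} proved that Bers' constant, the analogue of $s_g$ for pants decompositions, is strictly increasing in $g$, and they recorded the following as open problems.

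\begin{question}\label{q:hyp}
Is $s_g$ an increasing function of $g$?
\end{question}

\begin{question}\label{q:riem}
Is $\sigma_g$ an increasing function of $g$?
\end{question}

They also asked whether $s_g$ has an asymptotic behavior at all. One difficulty is that the arithmetic examples only occur in special genera, and it is not obvious that an exceptional surface in one genus says anything about other genera. For this reason, lower bounds valid in every genus have been a separate subject. Katz and Sabourau \cite{KS} obtained one by surgery on arithmetic surfaces, and Cai \cite{Ca} recently proved that $s_g\ge\log g-12\log\log g$ for all large $g$. One motivation for question \ref{q:riem} was that a positive answer implies Loewner's inequality in every genus. That inequality has now been proved by Li \cite{Li}, by a different route based on a theorem of Chodosh and Vikman.

The goal of this article is to answer both questions asymptotically. We show that, for $g$ in a set of logarithmic density one,
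$$
\max_{h\le g}s_h\ \le\ \inf_{h\ge g}s_h+(\log g)^{1/2+o(1)}
$$
(theorem \ref{th:hyp}), and
$$
\sigma_h>\sigma_g\quad\text{for all}\quad h\ge g\left(1+(\log g)^{-1+o(1)}\right)
$$
(theorem \ref{th:riem}). The first statement comes from an inequality between $s_g$ and $s_h$ which holds for all $g\le h$ (theorem \ref{th:compare}). For consecutive genera we get $s_{g+1}\ge s_g-2\log s_g$, a loss of order $\log\log g$. Another consequence is that the lower and upper limits of $s_g/\log g$ can be computed along any sequence of genera which is not too sparse, for instance the powers of $2$. In particular the constant $\frac43$ holds in every genus.

These results fall short of exact monotonicity, and we do not show that $s_g/\log g$ converges. We do explain why question \ref{q:hyp} is harder than its counterpart for Bers' constants. The proof in \cite{BP} rests on adding topology to a surface without shortening any curve. For systoles, one would like to find a surface of genus $g+1$ with large systole which maps onto a given surface of genus $g$, with degree one and without increasing lengths. We show that this is impossible: if such a map lowers the genus by $k$, then its source has systole $O(\log(k+1))$ (theorem \ref{th:barrier}).

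The main construction is elementary. We remove round disks of large perimeter, glue in the extremal one-holed tori of Schmutz \cite{Sc}, and uniformize. Ahlfors' form of the Schwarz lemma \cite{Ah} shows that the last step shortens no curve. The tori do create shortcuts, but these are small, because the diameter of a hyperbolic disk is logarithmic in its perimeter.

Section \ref{sec:prelim} contains notation and basic properties. In section \ref{sec:lemmas} we carry out the construction. Sections \ref{sec:hyp} and \ref{sec:riem} treat hyperbolic and Riemannian surfaces respectively. The obstruction for maps of degree one is proved in section \ref{sec:barrier}.

\section{Notations and Preliminaries}\label{sec:prelim}

Surfaces are connected and orientable, and the indices of $s_g$ and $\sigma_g$ are at least $2$. The maximum defining $s_g$ exists by Mumford's compactness theorem \cite{Mu}. The letter $C$ denotes a positive universal constant, which may change from line to line. We use the following known bounds.

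\begin{theorem}\label{th:known}\mbox{}
\begin{enumerate}[a)]
\item For all $g$ we have $3<s_g\le2\log(4g-2)$.
\item There are genera $g_1<g_2<\cdots$ such that $g_{i+1}\le Cg_i$ and $s_{g_i}\ge\frac43\log g_i-C$.
\item For all $g$ we have $C^{-1}g/(\log g)^2\le\sigma_g\le Cg/(\log g)^2$.
\end{enumerate}
\end{theorem}

The upper bound in a) is \cite[Lemma 5.2.1]{Bu}. The lower bound is given by cyclic covers of the Bolza surface, whose systole is $2\operatorname{arccosh}(1+\sqrt2)>3$ \cite{Je}. Part b) is given by the congruence surfaces of prime level in \cite{BS}. Part c) is due to Gromov \cite{Gr} and to Buser and Sarnak \cite{BS}.

\begin{remark}
An upper bound $s_g\le\frac43\log g+C$ is announced in \cite{BM}. We do not use it. Its proof relies on an estimate $\lambda_k\le\frac14+Ck/\area$, which seems to us incompatible with the limiting distribution of eigenvalues on surfaces of large systole.
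\end{remark}

The next two properties are standard, and we include their proofs.

\begin{property}\label{pr:cover}
If $h-1=m(g-1)$ for an integer $m\ge1$, then $s_h\ge s_g$ and $\sigma_h\le m\sigma_g$.
\end{property}

\begin{proof}
A cyclic cover of degree $m$ of a surface of genus $g$ has genus $h$. Its area is $m$ times larger and its systole is no smaller.
\end{proof}

\begin{property}\label{pr:handle}
We have $\sigma_{g+1}\le\sigma_g+2$.
\end{property}

\begin{proof}
Let $X$ be a Riemannian surface of positive genus and systole $1$. Let $c$ be a shortest non-contractible curve and let $\alpha$ be a subarc of $c$ of length $\frac12$. We claim that every non-contractible curve of $X\setminus\alpha$ has length at least $1$.

If not, there is a simple one, $\gamma$, of length less than $1$. It bounds a disk in $X$, and this disk contains $\alpha$. Since $c$ is not contained in the disk, $\alpha$ extends to a subarc of $c$ which lies in the disk and has its endpoints on $\gamma$. Replace this subarc by the shorter arc of $\gamma$ with the same endpoints. This shortens $c$ within its homotopy class, a contradiction.

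Now slit in this way a surface of genus $g$ and systole $1$, and also the flat unit square torus. Join the two slits by a flat cylinder of circumference and height $1$. The genus has increased by $1$ and the area by $2$. A closed curve of length less than $1$ cannot cross the cylinder. It can thus be pushed into one of the two slit surfaces without getting longer, so it is contractible. Finally, the metric can be smoothed with arbitrarily small changes in area and systole.
\end{proof}

The following quantities measure the failure of monotonicity.

\begin{definition}
The {\it drop} and the {\it delay} at $g$ are
$$
\Delta_g=\max_{h\le g}s_h-\inf_{h\ge g}s_h
\qquad\text{and}\qquad
\delta_g=\max\left\{\log\frac hg\ :\ h\ge g,\ \sigma_h\le\sigma_g\right\}.
$$
A statement holds for {\it almost all} $g$ if the set $E$ of exceptions has logarithmic density zero, that is, if $\sum_{g\in E,\,g\le H}1/g=o(\log H)$.
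\end{definition}

Both quantities are non-negative. All drops vanish if and only if $s_g$ is non-decreasing, and all delays vanish if and only if $\sigma_g$ is strictly increasing. Theorem \ref{th:known} gives only $\Delta_g\le C\log g$ and $\delta_g\le C$.

\section{Main lemmas}\label{sec:lemmas}

We begin with the handles to be inserted. These are the tori shown to be extremal by Schmutz \cite{Sc}.

\begin{lemma}\label{lem:torus}
For each $L>0$ there is a hyperbolic one-holed torus $T_L$, with geodesic boundary of length $3L$, in which every non-contractible closed curve has length greater than $L$.
\end{lemma}

\begin{proof}
Put $x=1+2\cosh(L/2)>3$ and take the torus with Fricke trace coordinates $(x,x,x)$. Its boundary length $P$ satisfies
$$
2\cosh(P/2)=x^3-3x^2+2=(x-1)^3-3(x-1)=2\cosh(3L/2).
$$
The traces of the other interior simple closed geodesics are obtained by successive moves $(u,v,w)\mapsto(u,v,uv-w)$, where $w$ is not the entry created last. By induction, each move creates an entry larger than the other two. So all these traces are at least $x>2\cosh(L/2)$. This suffices, because a shortest non-contractible curve is a simple closed geodesic.
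\end{proof}

Next we need a version of Ahlfors' lemma \cite{Ah}.

\begin{lemma}\label{lem:schwarz}
Let $Z$ be obtained from a closed hyperbolic surface by removing round open disks with disjoint embedded closures, and gluing to each boundary circle, by arc length, a compact hyperbolic surface with one geodesic boundary component of the same length. Then $Z$ carries a hyperbolic metric in which no curve is shorter than in the glued metric.
\end{lemma}

\begin{proof}
Near a circle of radius $r$, the glued metric is $dt^2+f(t)^2d\theta^2$, where $f(t)=\sinh r\cosh t$ for $t\le0$ and $f(t)=\sinh(r+t)$ for $t\ge0$. With $d\tau=dt/f$ it becomes $f^2(d\tau^2+d\theta^2)$. So the conformal structure extends across the circle, and there $\partial_\tau\log f=f'(t)$ jumps upward, from $0$ to $\cosh r$.

Write the glued metric as $e^{2u}m_0$, where $m_0$ is the hyperbolic metric of this conformal structure. The function $u$ is continuous. Because of the upward jump, it cannot attain its maximum on one of the circles. Away from the circles both metrics have curvature $-1$, so the Laplacian of $u$ with respect to $m_0$ equals $e^{2u}-1$. At the maximum this is non-positive. Hence $u\le0$ everywhere.
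\end{proof}

The following lemma is the main step.

\begin{lemma}\label{lem:insert}
Let $X$ be a closed hyperbolic surface of genus $g$ with $\sys(X)\ge L$, and define $r$ by $2\pi\sinh r=3L$. Suppose that $2r+3\le D\le L$, and that $X$ contains $k\ge1$ points at pairwise distance at least $D$. Then
$$
s_{g+k}\ge L\left(1-\frac{2r}{D}\right).
$$
\end{lemma}

\begin{proof}
Put $d=D-2r\ge3$ and $S=\sinh r$. Since $L\ge3$, we have $S>1$. As $D\le L$, any two distinct lifts of our points to the hyperbolic plane $\HH$ are at distance at least $D$. So the closed disks of radius $r$ around these lifts are at pairwise distance at least $d$. Their images in $X$ are $k$ disjoint embedded disks of perimeter $3L$. Replace each of them by a copy of $T_L$, and call the result $Z$. It has genus $g+k$.

By lemma \ref{lem:schwarz} it suffices to show that $\sys(Z)\ge Ld/D$ in the glued metric. Let $\gamma$ be a shortest non-contractible curve of $Z$, and suppose that $\ell(\gamma)<Ld/D$.

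\medskip
\noindent{\it First step: $\gamma$ gives a closed polygon in $\HH$.}
By lemma \ref{lem:torus}, $\gamma$ is not contained in one of the closed tori. It is not disjoint from all of them either, since it would then be a closed geodesic of $X$. Call {\it bridges} the maximal open subarcs of $\gamma$ lying outside the tori. A bridge is a geodesic segment of $X$. Since disks are convex, a lift of a bridge joins two distinct disks, so its length is at least $d$.

Thus there are $j\le\ell(\gamma)/d$ bridges. They alternate with $j$ subpaths contained in the tori, which we call {\it passages} and which may be reduced to points. Replace each passage by the chord of the corresponding disk with the same endpoints. We obtain a closed curve in $X$ of length at most
$$
\ell(\gamma)+2rj\le\ell(\gamma)\,\frac Dd<L.
$$
This curve is contractible, so it lifts to a closed polygon in $\HH$. The polygon visits at least two disks.

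\medskip
\noindent{\it Second step: the outermost passage.}
Let $o$ be the center of one of the visited disks. Among the visited disks choose one whose center $c$ is farthest from $o$, and put $R=d_\HH(o,c)>0$. Fix one visit to this disk. The incoming bridge goes from a point $z_-$ to a point $a$ of its boundary circle, and the outgoing bridge goes from a point $b$ of this circle to a point $z_+$. Let $\phi\in(-\pi,\pi]$ be the polar angle at $c$, normalized by $\phi(o)=0$.

Let $c'$ be the center of the disk containing $z_+$ or $z_-$, and put $t=d_\HH(c,c')\ge D$. Since $d_\HH(o,c')\le R$, the law of cosines gives
$$
\cos\phi(c')\ge\coth R\,\tanh\frac t2\ge\tanh\frac D2.
$$
Hence
$$
|\phi(c')|\le\tan|\phi(c')|\le\frac1{\sinh(r+d/2)}\le\frac{e^{-3/2}}{S}.
$$
The disk around $c'$ is seen from $c$ under a half-angle $\psi$ satisfying
$$
\sin\psi=\frac{S}{\sinh t}\le\frac{S}{e^{3}\sinh2r}\le\frac{e^{-3}}{2S},
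$$
so $\psi\le e^{-3}/S$. Together these give
\begin{equation}\label{eq:narrow}
|\phi(z_\pm)|<\frac{0.3}{S}.
\end{equation}

The outgoing bridge does not enter the disk around $c$, so it lies in the outer half-plane bounded by the tangent line at $b$. Seen from $c$, this half-plane lies within angle $\arctan(1/S)\le1/S$ of $b$. The same holds for the incoming bridge and $a$. By \eqref{eq:narrow}, both $a$ and $b$ lie on the arc $|\phi|<1.3/S$ of the circle. Let $\beta$ be the subarc of it from $a$ to $b$. Its length is less than $2.6$.

The passage from $a$ to $b$ has length at most $\ell(\gamma)-3$. So it forms with $\beta$ a loop of length less than $L$ in $T_L$, and by lemma \ref{lem:torus} it is homotopic to $\beta$ with fixed endpoints. In $T_L$ the arc $\beta$ is geodesic, hence is the unique shortest path in its homotopy class. By the minimality of $\gamma$, the passage is $\beta$ itself.

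\medskip
\noindent{\it Third step: the contradiction.}
The path from $z_-$ to $z_+$ therefore stays outside the open disks. It is locally shortest, so it has no corners. This means that both bridges are tangent to the circle and prolong $\beta$. If $a=b$, they form a single geodesic segment tangent to the circle. Up to reflection, we may assume that $\phi$ increases along the path.

The triangle $c\,b\,z_+$ has a right angle at $b$, and its side $bz_+$ has length at least $3$. Its angle at $c$ is thus at most $1/S$ and at least
$$
\arctan\frac{\tanh3}{S}\ge\frac\pi4\cdot\frac{\tanh3}{S}>\frac{0.7}{S}.
$$
The same holds for the triangle $c\,a\,z_-$. The angle $\phi$ stays in $(-2.3,2.3)$ along the path, so
$$
\phi(z_+)-\phi(z_-)>\frac{1.4}{S}.
$$
This contradicts \eqref{eq:narrow}.
\end{proof}

\begin{remark}
We have $e^r\le2S+\frac1{2S}=\frac{3L}\pi+\frac\pi{3L}$. Therefore
\begin{equation}\label{eq:r}
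r<\log L\qquad\text{for }L\ge5.
\end{equation}
\end{remark}

The last lemma says that a monotone function which grows slowly can rarely jump.

\begin{lemma}\label{lem:sum}
Let $F:\R\to\R$ be non-decreasing and bounded below, and let $a,b\ge0$ be integers. Then
$$
\sum_{2\le g\le H}\frac{F(\log g+a)-F(\log g-b)}{g}\le2(a+b+1)\bigl(F(\log H+a+1)-\inf F\bigr).
$$
\end{lemma}

\begin{proof}
Group the terms according to $j=\lceil\log g\rceil$. In each group the sum of the weights $1/g$ is at most $2$, and the numerators are at most $F(j+a)-F(j-b-1)$. When we sum over $j$, each increment $F(i)-F(i-1)$ is counted at most $a+b+1$ times.
\end{proof}

\section{Maximal systoles of hyperbolic surfaces}\label{sec:hyp}

We first compare two arbitrary genera.

\begin{theorem}\label{th:compare}
For every $g\ge2$,
$$
s_{g+1}\ge s_g-2\log s_g.
$$
Moreover, let $h\ge g$ and let $k$ be the remainder of $h-1$ modulo $g-1$. If $k=0$ then $s_h\ge s_g$, and otherwise
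$$
s_h\ge s_g-5\log s_g\cdot\max\left\{1,\frac{s_g}{\log(h/k)}\right\}.
$$
\end{theorem}

\begin{remark}
We have $k<g$ and $k\le h-g$. So for $0<\varepsilon<1$ and $g\ge16$,
\begin{equation}\label{eq:eps}
s_h\ge s_g-\frac C\varepsilon\log\log g
\qquad\text{if}\quad g\le h\le g+g^{1-\varepsilon}\quad\text{or}\quad h\ge g^{1+\varepsilon}.
\end{equation}
\end{remark}

\begin{proof}
Let $X$ be a hyperbolic surface of genus $g$ with systole $L=s_g>3$.

If $L-2\log L\le3$, the first inequality follows from $s_{g+1}>3$. Otherwise $L>5$, and \eqref{eq:r} gives $2r+3\le L$. We then apply lemma \ref{lem:insert} with one point and $D=L$, and get $s_{g+1}\ge L-2r\ge L-2\log L$.

The case $k=0$ is property \ref{pr:cover}. Now let $h-1=m(g-1)+k$ with $1\le k<g-1$, and put $D=\min\{L,\log(h/k)\}$. We must show that
$$
s_h\ge L\left(1-\frac{5\log L}{D}\right).
$$
We may assume that $D\ge5\log L$, as the right-hand side is otherwise negative. Then $L\ge D>5$, and $D\ge2\log L+3\ge2r+3$.

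Let $X'$ be a cyclic cover of $X$ of degree $m$. It has genus $h-k$ and systole at least $L$. Take a maximal set of points of $X'$ at pairwise distance at least $D$. The balls of radius $D$ around them cover $X'$, and each has area at most $\pi e^D$. Since $h\le2m(g-1)$, the number of points is at least
$$
4m(g-1)e^{-D}\ge4m(g-1)\frac kh\ge k.
$$
The result follows from lemma \ref{lem:insert} applied to $X'$, together with \eqref{eq:r}.
\end{proof}

We can now prove the asymptotic answer to question \ref{q:hyp}.

\begin{theorem}\label{th:hyp}
For $H\ge16$,
$$
\frac1{\log H}\sum_{2\le g\le H}\frac{\Delta_g}{g}\le C\sqrt{\log H\,\log\log H}.
$$
In particular, for almost all $g$,
$$
\max_{h\le g}s_h\le\inf_{h\ge g}s_h+\sqrt{\log g}\,\log\log g.
$$
\end{theorem}

\begin{proof}
Put $x=\log H$ and $b=\lceil\sqrt{x\log x}\,\rceil$. Let $F(t)=\max\{s_g:2\le g\le e^t\}$, with $F(t)=0$ for $t<\log2$.

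Let $g\le H$ and $h\ge g$, and suppose that $2\le g'\le ge^{-b}$. The remainder $k$ of $h-1$ modulo $g'-1$ is less than $g'$, so either $k=0$ or $\log(h/k)\ge b$. Since $s_{g'}\le Cx$ and $b\le Cx$, theorem \ref{th:compare} gives
$$
s_h\ge s_{g'}-C\,\frac{x\log x}{b}\ge s_{g'}-Cb.
$$
Taking the best $g'$, we obtain
$$
\Delta_g\le F(\log g)-F(\log g-b)+Cb.
$$
This also holds when there is no admissible $g'$, because then $F(\log g-b)=0$. Lemma \ref{lem:sum} and the bound $F(x+1)\le Cx$ now give $\sum_{g\le H}\Delta_g/g\le Cbx$. This is the first statement.

For the second, fix $\eta>0$. By Markov's inequality, the exceptions in $[H^\eta,H]$ have total weight $\sum1/g=o(\log H)$. Those below $H^\eta$ have weight at most $\eta\log H$. As $\eta$ is arbitrary, the exceptions have logarithmic density zero.
\end{proof}

Theorem \ref{th:compare} also shows that the first order behavior of $s_g$ is determined by very few genera.

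\begin{corollary}
Let $h_1<h_2<\cdots$ be genera with $\log h_{i+1}/\log h_i\to1$. Then
$$
\liminf_{g\to\infty}\frac{s_g}{\log g}=\liminf_{i\to\infty}\frac{s_{h_i}}{\log h_i}
\qquad\text{and}\qquad
\limsup_{g\to\infty}\frac{s_g}{\log g}=\limsup_{i\to\infty}\frac{s_{h_i}}{\log h_i}.
$$
\end{corollary}

\begin{proof}
Fix $0<\varepsilon<\frac12$. For large $g$ there are terms $h_i\in[g^{1-2\varepsilon},g^{1-\varepsilon}]$ and $h_j\in[g^{1+\varepsilon},g^{1+2\varepsilon}]$. By \eqref{eq:eps},
$$
(1-2\varepsilon)\frac{s_{h_i}}{\log h_i}-o(1)\le\frac{s_g}{\log g}\le(1+2\varepsilon)\frac{s_{h_j}}{\log h_j}+o(1).
$$
Let $g\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\begin{corollary}
For all $h\ge16$ we have $s_h\ge\frac43\log h-C\sqrt{\log h\,\log\log h}$.
\end{corollary}

\begin{proof}
We may assume that $h$ is large. Put $b=\sqrt{\log h\,\log\log h}$. By theorem \ref{th:known} b) there is a genus $g$ with $b\le\log(h/g)\le b+C$ and $s_g\ge\frac43\log g-C$. Theorem \ref{th:compare} gives $s_h\ge s_g-Cb$.
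\end{proof}

In particular the error term in theorem \ref{th:hyp} is $o(s_g)$. So along a set of logarithmic density one, $\max_{h\le g}s_h$, $s_g$ and $\inf_{h\ge g}s_h$ are asymptotic to one another.

\section{Systolic areas of Riemannian surfaces}\label{sec:riem}

For Riemannian metrics, property \ref{pr:handle} takes the place of lemma \ref{lem:insert}. Since $\sigma_g$ grows almost linearly, the same averaging now yields a strict inequality with no error term.

\begin{theorem}\label{th:riem}
For $H\ge16$,
$$
\sum_{2\le g\le H}\frac{\delta_g}{g}\le C(\log\log H)^2.
$$
In particular, for almost all $g$,
$$
\sigma_h>\sigma_g\qquad\text{for every}\qquad h\ge g\left(1+\frac{(\log\log g)^3}{\log g}\right).
$$
\end{theorem}

\begin{proof}
Put $p_g=\sigma_g/(g-1)$ and
$$
F(t)=\max\bigl\{-\log p_g\ :\ 2\le g\le\max(2,e^t)\bigr\}.
$$
Let $x=\log H$ and $b=\lceil3\log x\rceil$. By theorem \ref{th:known} c), there is a universal integer $a$ such that $\delta_g\le a$ for all $g$, and
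\begin{equation}\label{eq:range}
F(x+a+1)-\inf F\le C\log x.
\end{equation}

Let $2e^b\le g\le H$. Suppose that $h\ge g$ and $\sigma_h\le\sigma_g$. Then $h\le e^ag$ and
$$
\frac hg\le\frac{h-1}{g-1}\le\frac{p_g}{p_h}.
$$
It follows that
\begin{equation}\label{eq:delay}
\delta_g\le F(\log g+a)+\log p_g.
\end{equation}

Next let $2\le g'\le ge^{-b}$, and write $g-1=m(g'-1)+k$ with $0\le k<g'-1$. Properties \ref{pr:cover} and \ref{pr:handle} give $\sigma_g\le m\sigma_{g'}+2k$, so $p_g\le p_{g'}+2e^{-b}$. As $p_{g'}\ge C^{-1}x^{-2}$ and $e^{-b}\le x^{-3}$, we get $\log p_g\le\log p_{g'}+C/x$. Taking the best $g'$ and using \eqref{eq:delay},
$$
\delta_g\le F(\log g+a)-F(\log g-b)+\frac Cx.
$$
By lemma \ref{lem:sum} and \eqref{eq:range}, the genera $g\ge2e^b$ contribute at most $C(\log x)^2$ to the sum. The smaller ones contribute at most $Cab\le C\log x$. This proves the first statement.

As in theorem \ref{th:hyp}, Markov's inequality then gives $\delta_g<\frac12(\log\log g)^3/\log g$ for almost all $g$. The second statement follows, since $\log(1+y)\ge y/2$ for $0\le y\le1$.
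\end{proof}

\section{Maps of degree one}\label{sec:barrier}

The surfaces built in lemma \ref{lem:insert} map to $X$ with degree one, and the loss in the lemma comes from curves which this map lengthens. One might hope to avoid the loss with a better construction. The following theorem rules this out.

\begin{theorem}\label{th:barrier}
Let $X$ and $Y$ be closed hyperbolic surfaces of genus $g$ and $g+k$, with $k\ge1$. If there is a $1$-Lipschitz map $f:Y\to X$ of degree one, then
$$
\sys(Y)\le C\log(k+1).
$$
\end{theorem}

\begin{remark}
The constant does not depend on $g$. So for large $g$, a surface of genus $g+1$ with systole comparable to $s_g$ admits no such map to any hyperbolic surface of genus $g$.
\end{remark}

\begin{proof}
We may assume that $\sys(Y)>8$. Let $V(\rho)=2\pi(\cosh\rho-1)$. The signed Jacobian $J$ of $f$ is at most $1$ almost everywhere. As $f$ has degree one, $\int_{f^{-1}(E)}J=\area(E)$ for every Borel set $E\subset X$. Hence
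$$
\mu(E)=\area(f^{-1}(E))-\area(E)
$$
defines a non-negative measure on $X$, of total mass $4\pi k$.

\medskip
\noindent{\it First step: $f$ is almost injective outside a small set.}
Call $x\in X$ {\it bad} if $f^{-1}(B(x,\frac1{10}))$ has diameter greater than $2$. In that case $f^{-1}(B(x,1))$ contains two disjoint embedded balls of radius $\frac9{10}$, and so
$$
\mu(B(x,1))\ge2V(\tfrac9{10})-V(1)>1.
$$
A maximal set of bad points at pairwise distance at least $2$ therefore has at most $4\pi k$ elements $x_i$.

Let $U\subset Y$ be the preimage of the set of bad points, and let $N\subset U$ be a maximal set of points at pairwise distance at least $1$. The balls of radius $\frac12$ around the points of $N$ are disjoint. They lie in the preimage of $\bigcup_iB(x_i,3)$, which has area at most $4\pi k(V(3)+1)$. So $|N|\le Ck$.

Let $G$ be the graph with vertex set $N$ in which two points are adjacent if they are at distance at most $4$. Its degrees are at most $V(\frac92)/V(\frac12)$, so it has at most $Ck$ edges. We map $G$ to $Y$ by sending edges to shortest geodesics.

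\medskip
\noindent{\it Second step: $G$ carries the homology killed by $f$.}
We use coefficients in $\Z/2\Z$. Let $K$ be the kernel of $f_*:H_1(Y)\to H_1(X)$. Since $f$ has degree one, $f_*$ is onto and $\dim K=2k$. We claim that $K$ is contained in the image of $H_1(G)$.

Triangulate $X$ and $Y$ with simplices of diameter less than $\frac1{30}$, in such a way that $f$ has a simplicial approximation $\varphi$. For each vertex $v$ of $X$ choose a point $\hat v\in f^{-1}(v)$. For each unordered pair of points $p,q\in Y$ fix a shortest geodesic $[p,q]$, and set $[p,p]=0$.

Represent a class in $K$ by a cycle of edges $z$, and regard each edge $yy'$ of $z$ as the segment $[y,y']$. We have $\varphi(z)=\partial c$ for a simplicial $2$-chain $c$ of $X$. To each edge $yy'$ of $z$ and to each triangle $uvw$ of $c$ we associate, respectively, the polygons
$$
[y,y']+[y',\widehat{\varphi y'}]+[\widehat{\varphi y'},\widehat{\varphi y}]+[\widehat{\varphi y},y]
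\qquad\text{and}\qquad
[\hat u,\hat v]+[\hat v,\hat w]+[\hat w,\hat u].
$$
As a formal sum of segments, $z$ is the sum of all these polygons.

The images under $f$ of the vertices of one polygon are at pairwise distance less than $\frac1{10}$. So if a polygon has a vertex outside $U$, all its sides have length at most $2$, and it is contractible. Let $z'$ be the sum of the remaining polygons. Then $z'$ is homologous to $z$, and all its segments have their endpoints in $U$. Moreover, $z'$ is also the sum of $z$ and of the discarded polygons, so all its segments have length at most $2$.

Move each endpoint to a point of $N$ at distance at most $1$. This turns $z'$ into a cycle of $G$. The two cycles differ by quadrilaterals of perimeter at most $8$, which are contractible. The claim follows.

\medskip
\noindent{\it Third step: a short cycle.}
Take a spanning forest of $G$. By the claim, we can add to it $2k$ edges whose fundamental cycles are linearly independent in $H_1(Y)$. The resulting graph has first Betti number $2k$ and at most $Ck$ edges, and each of its cycles is non-zero in $H_1(Y)$.

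A graph with $e$ edges and first Betti number $b\ge2$ contains a cycle with at most $Ce(\log b)/b$ edges \cite{BSz}. So our graph has a cycle with at most $C\log(2k)$ edges. Its image in $Y$ is a non-contractible curve of length at most $C\log(k+1)$.
\end{proof}

\end{document}
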